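\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{\textbf{Remark}}

\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}

\title{\textbf{Local-global principle for the Witt index over fraction fields of henselian domains of arbitrary dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
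Let $L$ be the fraction field of an excellent henselian local domain of dimension $n\ge 1$, with arbitrary residue field of characteristic $\neq 2$. We prove that the Witt index of a quadratic form over $L$ differs by at most $n-1$ from the minimum of its Witt indices at the divisorial valuations of $L$. This bound is optimal whenever $n-1$ is a power of $2$. It follows that $m$-fold Pfister forms, the $m$-th power of the fundamental ideal and sums of $2^{m-1}$ squares satisfy the local-global principle when $n\le 2^{m-1}$. All three can fail to do so when $n=2^{m-1}+1$. The proof rests on a patching method for non-archimedean analytic spaces of any dimension.
\end{abstract}

\section{Statements of results}

Let $R$ be an excellent domain of dimension $n\ge1$ in which $2$ is invertible, with fraction field $L$. Denote by $\Omega_R$ the set of \emph{divisorial} valuations of $L$, that is, the discrete valuations given by codimension $1$ points of normal integral schemes proper and birational over $\Spec R$. The completion of $L$ at $w\in\Omega_R$ is written $L_w$. Quadratic forms are assumed nonsingular, and $i(q)$ is the Witt index of $q$.

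When $R$ is henselian local and $n=2$, much is known about the analog of the Hasse--Minkowski theorem over $L$. Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{CTOP} obtained it in ranks $3$ and $4$ for separably closed or finite residue fields. Hu \cite{Hu1} removed this restriction and treated higher ranks for certain rings $A[\![y]\!]$; see also \cite{Hu2}. Harbater, Hartmann and Krashen \cite[Coro.\;4.7]{HHK3} proved it in all ranks $\ge3$ for complete rings that are regular or equicharacteristic, and Becher, Grimm and Gupta \cite{BGG} have recently reduced the set of valuations needed. In rank $2$ the principle can fail \cite{Ja,CTOP}. The situation is similar for function fields of curves over complete fields \cite{HHK1,CTPS,Me}; over a discretely valued base, the global Witt index is at most $1$ less than the least local one \cite{HHK2}.

These results depend on the closed fiber of a model being a curve, and we know of no published counterpart for $n\ge3$, even over $k(\!(x,y,z)\!)$. In view of the failure in rank $2$, the natural question in higher dimension is how far the global Witt index can fall below the local ones. Local-global principles of this refined kind were formulated by Cassady \cite{Ca}. In this paper we prove that the loss is at most $n-1$, with no hypothesis on the residue field, on the singularities of $R$ or on the form.

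\begin{thm}\label{main}
Let $R$ be an excellent domain of finite dimension $n$ in which $2$ is invertible. Assume that $R$ is henselian along a nonzero ideal; for instance, $R$ is henselian local and $n\ge1$. Then for every quadratic form $q$ over $L=\mathrm{Frac}(R)$,
\[
i(q)\;\ge\;\min_{w\in\Omega_R} i(q_{L_w})-(n-1)\,.
\]
In particular, if $q$ has Witt index $\ge n$ over every $L_w$, then $q$ is isotropic over $L$.
\end{thm}

Thus the kernel of $W(L)\to\prod_w W(L_w)$ consists of classes of forms of rank at most $2n-2$. For forms whose Witt index moves in large steps, the error term disappears.

\begin{thm}\label{hasse}
Let $R$ be as in Thm.\;$\ref{main}$ and let $m\ge1$ be an integer with $n\le 2^{m-1}$.

$(\mathrm{i})$ The natural map $I^m(L)\to\prod_{w\in\Omega_R}I^m(L_w)$ is injective.

$(\mathrm{ii})$ Let $q=\pi\otimes\varphi$, where $\pi$ is an $(m-1)$-fold Pfister form and $\varphi$ has rank $\ge2$. If $q$ is isotropic over $L_w$ for every $w\in\Omega_R$, then it is isotropic over $L$. This applies in particular to $m$-fold Pfister forms.

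$(\mathrm{iii})$ An element of $L$ which is a sum of $2^{m-1}$ squares in $L_w$ for every $w\in\Omega_R$ is a sum of $2^{m-1}$ squares in $L$.
\end{thm}

So it is enough that $m$ be logarithmic in the dimension. The next result shows that this threshold is exact for every $m$.

\begin{thm}\label{sharp}
Let $m\ge1$ and $n=2^{m-1}+1$. There exist a normal excellent henselian local domain $R$ of dimension $n$ with residue field $\RR$ and an element $g\in L^*$ such that the $m$-fold Pfister form $2^{m-1}\times\langle1,-g\rangle$ is anisotropic over $L$ and hyperbolic over $L_w$ for every $w\in\Omega_R$.

For this form equality holds in Thm.\;$\ref{main}$, and the conclusions $(\mathrm{i})$, $(\mathrm{ii})$, $(\mathrm{iii})$ of Thm.\;$\ref{hasse}$ all fail.
\end{thm}

\begin{remark}
(1) There is no linear bound without the henselian hypothesis. On a product of $n$ very general complex elliptic curves, Gabber's theorem \cite[Appendix]{CT} provides an unramified $n$-fold Pfister form which is anisotropic over the function field (cf.\ \cite{AS}). It is hyperbolic at every divisorial valuation, since the residue fields are $C_{n-1}$. The loss is then $2^{n-1}$.

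(2) We do not determine the best bound when $n-1$ is not a power of $2$, nor for the special class of regular rings. For regular henselian local rings containing a field, parts (i) and (iii) of Thm.\;\ref{hasse} follow for all $m$ from purity for the Witt group \cite{OP}. For $n=2$, Thm.\;\ref{main} does not recover the finer results in rank $\ge3$ recalled above.
\end{remark}

The main step is an analytic statement. Let $R$ be a noetherian domain which is $t$-adically complete for some nonzero $t\in R$, and put $A=R[1/t]$. Let $M$ be the Berkovich spectrum of $A$, i.e., the compact space of semivaluations $x:A\to\RR\cup\{\infty\}$ such that $x\ge0$ on $R$ and $x(t)=1$. Let $\HH(x)$ be the completed residue field at $x$.

\begin{thm}\label{oka}
With this notation, assume that $\dim R\le n$ and $2\in A^*$. Let $q$ be a nonsingular quadratic form on $V=A^r$. If $i(q_{\HH(x)})\ge n$ for every $x\in M$, then $(V,q)$ has a hyperbolic plane as an orthogonal summand.
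\end{thm}

This applies, for example, to integral affinoid algebras of dimension $n-1$ over a complete discretely valued field of characteristic $\ne2$. We cut $M$ along level sets $x(f)=a$ for generic real numbers $a$. Two isotropic vectors given on the two sides of a cut can be modified and glued, provided that along the cut there is a third one orthogonal to both. Finding the third vector is a problem of the same kind, in which one hyperbolic plane has been used up. On the other hand, each successive cut raises the rational rank of the valuations by one, so that after $n$ cuts nothing is left.

The combination of Runge approximation with Cartan's lemma comes from Oka theory \cite{Fo} and from field patching \cite{HHK1}. Cutting a curve at points of irrational radius is the method of Mehmeti \cite{Me}, and our general position argument is in the spirit of the stable range theorems of Serre and Bass. The new ingredient is the induction on nested cuts.

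Section\;2 passes from divisorial valuations to arbitrary ones. Thm.\;\ref{oka} is proved in Sections\;3--5, and Thms.\;\ref{main} and \ref{hasse} are deduced in Section\;6. The last section proves Thm.\;\ref{sharp}.

\section{Valuations coming from alterations}

We use two theorems of Springer \cite[Chapt.\;VI, \S1 and Chapt.\;VII, \S2]{Lam}. Over a complete discretely valued field of residue characteristic $\neq2$, the Witt index of a form is the sum of the Witt indices of its two residue forms. Also, a field extension of odd degree does not change the Witt index.

We also need Gabber's prime-to-$\ell$ local uniformization theorem for $\ell=2$, in the following form \cite[Exp.\;IX, Thm.\;1.1 and Exp.\;II, Thm.\;3.2.1]{ILO}.

\begin{thm}[Gabber]\label{gabber}
Let $R$ be an excellent domain in which $2$ is invertible, and let $0\ne a\in R$. There are finitely many regular integral schemes $X_\alpha$, dominant, generically finite and of finite type over $\Spec R$, with the following properties.

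$(\mathrm{i})$ The zero locus of $a$ on $X_\alpha$ is the support of a $($possibly empty$)$ strict normal crossing divisor.

$(\mathrm{ii})$ There are an integral scheme $Y$, a proper surjective generically finite morphism $Y\to\Spec R$ of odd degree, and a Nisnevich covering of $Y$ each member of which admits an $R$-morphism to some $X_\alpha$.
\end{thm}

\begin{prop}\label{allval}
Let $R$ be an excellent domain in which $2$ is invertible and $q$ a quadratic form over its fraction field $L$. Let $v$ be a nontrivial valuation of $L$, of any rank, whose ring contains $R$, and let $L^h$ be the henselization of $L$ at $v$. Then $i(q_{L^h})\ge i(q_{L_w})$ for some $w\in\Omega_R$.
\end{prop}

\begin{proof}
Write $q=\langle a_1,\dotsc,a_r\rangle$ with $a_i\in R$ and apply Thm.\;\ref{gabber} to $a=a_1\cdots a_r$. Let $L'$ be the function field of $Y$. The algebra $L'\otimes_LL^h$ is the product of the henselizations of $L'$ at the extensions of $v$, so one of them, say $F$, has odd degree over $L^h$. Hence $i(q_{L^h})=i(q_F)$.

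The valuation ring $\mathcal{O}_F$ of $F$ has a center on $Y$. As $\mathcal{O}_F$ is henselian, the morphism $\Spec\mathcal{O}_F\to Y$ lifts to the Nisnevich covering, and we get an $R$-morphism $\Spec\mathcal{O}_F\to X_\alpha$ for some $\alpha$. Let $\mathcal{O}$ be the local ring of $X_\alpha$ at the image of the closed point and $\kappa$ its residue field. The center $\fp$ of $v$ on $R$ is nonzero, so $h=\dim\mathcal{O}\ge1$. For a suitable regular system of parameters $t_1,\dotsc,t_h$ of $\mathcal{O}$, each $a_i$ is a unit times a monomial. Over both $\mathrm{Frac}(\mathcal{O})$ and $F$ we thus have
\[
q\;\cong\;\mathop{\bot}_{\varepsilon\in\{0,1\}^h}t^{\varepsilon}q_\varepsilon\,,
\]
where the $q_\varepsilon$ are (possibly empty) diagonal forms with coefficients in $\mathcal{O}^*$. Let $\ov{q}_\varepsilon$ be their reductions over $\kappa$. Hensel's lemma in $\mathcal{O}_F$ gives $i(q_F)\ge\sum_\varepsilon i(\ov{q}_\varepsilon)$.

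Let $w'$ be the valuation of $\mathrm{Frac}(\mathcal{O})$ obtained by blowing up the closed point. It has uniformizer $t_1$ and residue field $\kappa(z_2,\dotsc,z_h)$, where $z_l=t_l/t_1$. We have $t^\varepsilon=t_1^{|\varepsilon|}z_2^{\varepsilon_2}\cdots z_h^{\varepsilon_h}$, and $\varepsilon$ is determined by the parities of these exponents. Embedding the residue field in $\kappa(\!(z_2)\!)\cdots(\!(z_h)\!)$ and applying Springer's theorem $h$ times, we see that the Witt index of $q$ over the completion at $w'$ is at most $\sum_\varepsilon i(\ov{q}_\varepsilon)$. The same bound holds over the subfield $L_w$, where $w=w'|_L$.

It remains to see that $w\in\Omega_R$ (compare \cite[Lemma\;3.1]{Hu1}). By the dimension formula, the residue field of $w'$ has transcendence degree $\hgt\fp-1$ over $\kappa(\fp)$. As $\mathrm{Frac}(\mathcal{O})/L$ is finite, so does that of $w$. Adjoin to $R$ lifts in $\mathcal{O}_w$ of a transcendence basis, and normalize. We obtain a normal $R$-subalgebra $R'\subseteq\mathcal{O}_w$ of finite type on which, by the dimension formula again, the center of $w$ has height $1$. Since $\Spec R'$ is open in a normal proper model of $\Spec R$, we are done.
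\end{proof}

\section{Cells and their neighborhoods}

In Sections\;3--5 we keep the notation and hypotheses of Thm.\;\ref{oka}. Since $t$ is not a unit of $R$, we have $M\neq\emptyset$ and $r\ge 2n\ge2$.

Let $X=\mathrm{Spa}(A,A^+)$, where $A^+$ is the integral closure of $R$ in $A$. A \emph{Laurent subset} of $X$ is a subset $U$ defined by finitely many conditions $|f_i|\le1$ and $|g_j|\ge1$, with $f_i,g_j\in A\setminus\{0\}$. For such a subset,
\begin{equation}\label{ringdef}
\OO(U)=\wh{R'}[1/t]\,,\qquad R'=R[f_i,\,1/g_j]\subseteq\mathrm{Frac}(R)\,,
\end{equation}
where the completion is $t$-adic. We recall some facts from \cite[Thm.\;3.5]{Hub1} and \cite[\S1 and Thm.\;2.2]{Hub2}. The space $X$ is spectral and Laurent subsets are quasi-compact open. Since $R$ is noetherian, $\OO$ is a sheaf with $\OO(X)=A$. Every maximal ideal of $\OO(U)$ is the support of a point of $U$. The rings $\OO(U)$ are noetherian, and for Laurent subsets $U'\subseteq U$ the map $\OO(U)\to\OO(U')$ is flat, as it arises by localizing and completing noetherian rings.

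We identify $M$ with the set of rank $1$ points of $X$. For $x\in M$, let $\Gamma_x\subseteq\RR$ be the $\QQ$-vector space spanned by its value group.

\begin{lemma}\label{abh}
Let $U$ be a Laurent subset, $x\in M\cap U$, and $\fp_x$ the support of $x$ in $\OO(U)$. Then $\hgt\fp_x+\dim_\QQ\Gamma_x\le n$.
\end{lemma}

\begin{proof}
In \eqref{ringdef} we have $\dim\wh{R'}\le\dim R'\le n$, by the dimension inequality for the birational extension $R\subseteq R'$. The point $x$ defines a valuation which is nonnegative on the noetherian domain $\wh{R'}/(\fp_x\cap\wh{R'})$, of dimension at most $n-\hgt\fp_x$. By Abhyankar's inequality \cite[Thm.\;1]{Ab}, its rational rank is at most this dimension.
\end{proof}

A \emph{cell} is a subset $Z\subseteq M$ given by a finite list of inequalities of the form $x(f)\ge a$ or $x(f)\le a$, with $0\neq f\in A$ and $a\in\RR$. We say that $Z$ has \emph{level} $j$ if there is a $\QQ$-subspace $\Lambda\subseteq\RR$ of dimension $j+1$ contained in $\Gamma_x$ for all $x\in Z$. In this case, for $a\notin\Lambda$ the cell $Z\cap\{x(f)=a\}$ has level $j+1$. The cell $M$ has level $0$, and by Lemma\;\ref{abh} a cell of level $n$ is empty.

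Every $y\in X$ has a unique generization $\ov{y}\in M$, which has the same support. For $Z\subseteq M$, put $\wt{Z}=\{y\in X\,|\,\ov{y}\in Z\}$. A \emph{neighborhood} of a cell $Z$ will mean a Laurent subset containing $\wt{Z}$.

For a rational number $a=c/e$ with $e>0$, put
\[
X^+(f,a)=\{|f^et^{-c}|\le1\}\,,\qquad X^-(f,a)=\{|f^et^{-c}|\ge1\}\,.
\]
Then
\begin{equation}\label{strict}
\ov{y}(f)>a\;\Longrightarrow\;y\in X^+(f,a)\;\Longrightarrow\;\ov{y}(f)\ge a\,,
\end{equation}
and symmetrically for $X^-(f,a)$. A \emph{thickening} of a cell is the Laurent subset obtained as follows. Replace each defining inequality $x(f)\ge a$ by some $X^+(f,a')$ with $a'<a$ rational, replace each $x(f)\le a$ by some $X^-(f,a')$ with $a'>a$ rational, and intersect. By \eqref{strict}, thickenings are neighborhoods.

\begin{lemma}\label{nbhd}
$(\mathrm{i})$ If $Z$ is a cell, every open subset of $X$ containing $\wt{Z}$ contains a thickening of $Z$.

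$(\mathrm{ii})$ Let $x\in M$ and let $\Lambda\subseteq\RR$ be countable. Every open subset of $X$ containing $\wt{\{x\}}$ contains a thickening of a cell whose inequalities hold strictly at $x$ and have their constants outside $\Lambda$.
\end{lemma}

\begin{proof}
In each case the thickenings in question form a filtered family of constructible sets. By \eqref{strict}, their intersection is $\wt{Z}$ in the first case. It is $\wt{\{x\}}$ in the second, because any $x'\neq x$ is separated from $x$ by an inequality of the allowed kind. The lemma follows from the compactness of the constructible topology.
\end{proof}

\section{Gluing and moving isotropic vectors}

Put $b(u,v)=q(u+v)-q(u)-q(v)$. Let $B$ be an $A$-algebra and $W$ a direct summand of $V_B$, on which $q$ may be singular. For a $B$-algebra $B'$ define
\[
S_W(B')=\{\,s\in W_{B'}^\perp\;|\;q(s)=0,\text{ and }b(s,u)=1\text{ for some }u\in W_{B'}^\perp\,\}\,.
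\]
Since $W^{\perp\perp}=W$ in each fiber, the last condition means that $s(\fp)\notin W(\fp)$ for every prime $\fp$ of $B'$. We call $s,u\in S_W(B')$ \emph{partners} if $b(s,u)=1$. Every $s\in S_W(B')$ has a partner, as one sees by replacing $u$ with $u-q(u)s$.

Let $G(B')$ be the group of isometries of $V_{B'}$ fixing $W$ pointwise. If $s,u$ are partners and $N=(W_{B'}+B's+B'u)^\perp$, then for $y\in N$ the Eichler transformation
\[
E(u,y):\;v\longmapsto v+b(v,u)y-b(v,y)u-q(y)b(v,u)u
\]
lies in $G(B')$. From $W_{B'}^\perp=(B's+B'u)\,\bot\,N$ we see that the partners of $u$ are exactly the vectors
\begin{equation}\label{partners}
E(u,y)s=s+y-q(y)u\,,\qquad y\in N\,.
\end{equation}

For the next two lemmas, let $U$ be a Laurent subset and $0\ne f\in A$. Put $U_1=U\cap\{|f|\le1\}$, $U_2=U\cap\{|f|\ge1\}$ and $U_{12}=U_1\cap U_2$. Let $B,B_1,B_2,B_{12}$ be the rings of $U,U_1,U_2,U_{12}$, and let $W$ be a direct summand of $V_B$.

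With $R'$ as in \eqref{ringdef}, the completions $D_1,D_2,D_{12}$ of $R'[f]$, $R'[1/f]$, $R'[f,1/f]$ are rings of definition of $B_1,B_2,B_{12}$. Since $R'[f,1/f]=R'[f]+R'[1/f]$, the map $D_1\oplus D_2\to D_{12}$ is surjective. Moreover, \emph{the image of $B_2$ in $B_{12}$ is dense}, because it contains $R'$, $1/t$, $f$ and $1/f$.

\begin{lemma}[Cartan's lemma]\label{cartan}
Every $g\in G(B_{12})$ sufficiently close to $1$ can be written as $h_1^{-1}h_2$ with $h_i\in G(B_i)$.
\end{lemma}

\begin{proof}
For $\nu\in\{1,2,12\}$, give $B_\nu$ the norm $\|a\|=\inf\{2^{-k}\,|\,a\in t^kD_\nu\}$, and give matrices the maximum norm. Let $\mathfrak{g}\subseteq\mathrm{End}(V_B)$ be the module of endomorphisms which are skew for $b$ and vanish on $W$. Through $b$ it corresponds to the alternating forms on $V_B/W$. So it is a direct summand, and its formation commutes with base change.

Using a projector onto $\mathfrak{g}$ and the surjectivity of $D_1\oplus D_2\to D_{12}$, we find a constant $C$ such that every $\xi\in\mathfrak{g}_{B_{12}}$ is of the form $\xi_2-\xi_1$, with $\xi_i\in\mathfrak{g}_{B_i}$ and $\|\xi_i\|\le C\|\xi\|$. The Cayley transform $c(\xi)=(1+\xi)(1-\xi)^{-1}$ identifies a neighborhood of $0$ in $\mathfrak{g}_{B_\nu}$ with a neighborhood of $1$ in $G(B_\nu)$, and $c(\xi)=1+2\xi+O(\|\xi\|^2)$. So for $g=c(\xi)$ with $\xi$ small,
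\[
c(\xi_1)\,g\,c(\xi_2)^{-1}=c(\xi')\quad\text{with}\quad\|\xi'\|\le C'\|\xi\|^2\,,
\]
where $C'$ does not depend on $\xi$. We repeat this with $\xi'$ in place of $\xi$, and so on. The products of the successive factors $c(\xi_i)$ converge to elements $h_i\in G(B_i)$ such that $h_1gh_2^{-1}=1$.
\end{proof}

\begin{lemma}\label{glue}
Let $s_1\in S_W(B_1)$ and $s_2\in S_W(B_2)$. Assume that they are joined in $S_W(B_{12})$ by a finite sequence in which consecutive terms are partners. Then $S_W(B)\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $H$ be the closure of the image of $G(B_2)$ in the topological group $G(B_{12})$, and let $T=H\cdot S_W(B_2)\subseteq S_W(B_{12})$. We claim that all partners of an element $u\in T$ lie in $T$. Translating by $H$, we may assume $u\in S_W(B_2)$. Choose a partner $s$ of $u$ over $B_2$, and form the projective $B_2$-module $N$ as above. Its image in $N\otimes_{B_2}B_{12}$ is dense, so $E(u,y)\in H$ for all $y\in N\otimes_{B_2}B_{12}$. The claim now follows from \eqref{partners}.

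As $s_2\in T$, we get $s_1\in T$, say $s_1=hs$ with $h\in H$ and $s\in S_W(B_2)$. Choose $g_2\in G(B_2)$ so close to $h$ that Lemma\;\ref{cartan} gives $hg_2^{-1}=h_1^{-1}h_2$. Then $h_1s_1\in S_W(B_1)$ and $h_2g_2s\in S_W(B_2)$ agree over $B_{12}$. They glue to an isotropic vector $v\in W^\perp\subseteq V_B$. The ideal $b(v,W^\perp)$ is not contained in the support of any point of $U$, so it is the unit ideal.
\end{proof}

We now describe the modules $W$ that occur in the induction. Let $B$ be a noetherian $A$-algebra. A \emph{frame of length} $j$ over $B$ is a sequence $u_1,v_1,\dotsc,u_j,v_j$ of isotropic vectors of $V_B$ such that:

(a) they form a basis of a direct summand $W$ of $V_B$;

(b) the planes $Bu_l+Bv_l$ are pairwise orthogonal;

(c) for every prime $\fp$ of height $<n-j$, the number $d(\fp)$ of indices $l$ with $b(u_l,v_l)\in\fp$ is at most $\hgt\fp$.

\noindent The space $W(\fp)$ is then the orthogonal sum of $j-d(\fp)$ hyperbolic planes and of its radical, which has dimension $2d(\fp)$. By going-down, a frame remains a frame over any flat noetherian $B$-algebra.

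\begin{lemma}\label{special}
Let $B$ be a noetherian $A$-algebra. Given finitely many ideals $J$ of $B[Y_1,\dotsc,Y_k]$, there is $c\in B^k$ such that for each of them the ideal $J(c)\subseteq B$ obtained by setting $Y=c$ has height $\ge\hgt J$. $($The unit ideal has height $\infty$.$)$
\end{lemma}

\begin{proof}
By induction we may assume $k=1$. The differences $t^i-t^{i'}$, $i\ne i'$, are units of $A$. Hence a prime of $B[Y]$ contains at most one of the elements $Y-t^i$. Choose $c=t^i$ such that $Y-c$ lies in no minimal prime of any $J$. If $\fp\supseteq J(c)$ is prime, then $(\fp,Y-c)$ contains $J$ and is not minimal over it. So $\hgt\fp+1=\hgt(\fp,Y-c)\ge\hgt J+1$.
\end{proof}

\begin{lemma}\label{move}
Let $W$ be the span of a frame of length $j<n$ over a noetherian $A$-algebra $B$, and let $s_1,s_2\in S_W(B)$. There exists $s\in S_W(B)$, having a partner in common with $s_2$, such that for every prime $\fp$ of height $<n-j-1$:

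$(\mathrm{i})$ $s_1(\fp)$ and $s(\fp)$ are linearly independent modulo $W(\fp)$;

$(\mathrm{ii})$ if $d(\fp)=\hgt\fp$, then $b(s_1,s)\notin\fp$.
\end{lemma}

\begin{proof}
Put $h=n-j-1$. Choose a partner $u$ of $s_2$. The module $N=(W+Bs_2+Bu)^\perp$ has rank $r-2j-2\ge2h$. Let $e_1,\dotsc,e_k$ generate $N$, and over $B[Y_1,\dotsc,Y_k]$ put
\[
y=\sum Y_ie_i\,,\qquad s(Y)=s_2+y-q(y)u\,.
\]
Every specialization $s(c)$ is a partner of $u$.

Let $J$ be the ideal of the closed set where $s_1$ and $s(Y)$ are linearly dependent modulo $W$. We claim that $\hgt J\ge h$. Let $\mathfrak{P}\supseteq J$ be a prime, lying over $\fp\subseteq B$. We may assume $\hgt\fp<h$, so that $d=d(\fp)\le\hgt\fp$. Consider a geometric point of $V(J)$ over $\fp$. Since $s_1\notin W$ there, and both $s_1$ and $s(Y)$ are orthogonal to $W$, the vector $s(Y)$ lies in the span of $s_1$ and $\rad W$. It also satisfies $b(s(Y),u)=1$, so it lies in a fixed affine space of dimension $\le2d$. The same is then true of its projection $y$ to $N$. Hence the fiber of $V(J)$ over $\fp$ has codimension at least $2h-2d$ in $\mathbb{A}^k_{\kappa(\fp)}$, and
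\[
\hgt\mathfrak{P}\ge\hgt\fp+2h-2d\ge2h-d>h\,.
\]
This proves the claim.

Next let $\fp$ be a prime with $d(\fp)=\hgt\fp<h$. By (c), it is minimal over the ideal generated by those $b(u_l,v_l)$ that it contains. So there are only finitely many such primes. The polynomial
\[
\beta(Y)=b(s_1,s(Y))=b(s_1,s_2)+b(s_1,y)-q(y)\,b(s_1,u)
\]
is nonzero modulo $\fp$. Indeed, $q$ does not vanish identically on $N(\fp)$, whose radical is that of $W(\fp)$ and has dimension $2d(\fp)<2h$. So if $\beta$ were zero modulo $\fp$, then $s_1(\fp)$ would be orthogonal to $s_2$, $N$ and $u$. These span $W^\perp$, and we would get $s_1(\fp)\in W(\fp)$, which is false. Therefore the ideal $(\fp,\beta)$ has height $>\hgt\fp$.

Apply Lemma\;\ref{special} to $J$ and to these ideals $(\fp,\beta)$. The resulting vector $s=s(c)$ satisfies (i) and (ii).
\end{proof}

\section{Proof of Theorem \ref{oka}}

Thm.\;\ref{oka} is the case $j=0$, $Z=M$, $W=0$ of the following proposition. Indeed, the only neighborhood of $M$ is $X$, and two partners in $S_0(A)$ span a hyperbolic plane.

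\begin{prop}\label{induction}
Let $0\le j\le n$. Let $Z$ be a cell of level $j$, $U$ a neighborhood of $Z$, and $W$ the span of a frame of length $j$ over $\OO(U)$. Then $S_W(\OO(U'))\ne\emptyset$ for some neighborhood $U'\subseteq U$ of $Z$.
\end{prop}

\begin{proof}
We use descending induction on $j$. If $j=n$, then $Z$ is empty and we take $U'=\emptyset$, whose ring is zero.

Let $j<n$, and fix $\Lambda$ as in the definition of the level. Call a cell $Z'\subseteq Z$ \emph{good} if $S_W(\OO(U'))\neq\emptyset$ for some neighborhood $U'\subseteq U$ of $Z'$. A cell contained in a good cell is good. We have to show that $Z$ is good.

\medskip

Step 1. \emph{For every $x\in Z$ there is a cell $C_x$, whose inequalities hold strictly at $x$ and have their constants outside $\Lambda$, such that $Z\cap C_x$ is good.}

Let $\fp$ be the support of $x$ in $B=\OO(U)$. By Lemma\;\ref{abh} and condition (c), we have $d=d(\fp)\le\hgt\fp\le n-j-1$. Over $\HH(x)$, the nonsingular space $W^\perp/\rad W$ therefore has Witt index
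\[
i(q_{\HH(x)})-(j-d)-2d\;\ge\;n-j-d\;\ge\;1\,.
\]
So $W^\perp\otimes_B\HH(x)$ contains two isotropic vectors which are not orthogonal. We approximate them over the dense subfield $\kappa(\fp)$ and clear denominators. This yields $v,v'\in W^\perp$ such that
\[
\beta:=b(v,v')\notin\fp\quad\text{and}\quad x(\epsilon)>1\,,\quad\text{where }\;\epsilon=q(v)q(v')/\beta^2\,.
\]
For an integer $k>x(\beta)$, the rational subset $U''$ of $U$ defined by $|\beta|\ge|t^k|$ and $|q(v)q(v')|\le|t\beta^2|$ contains $\wt{\{x\}}$. In $\OO(U'')$ the element $\beta$ is a unit and $\epsilon$ is topologically nilpotent. So the equation $1-\mu+\epsilon\mu^2=0$ has a solution $\mu=1+\epsilon+2\epsilon^2+\cdots$ in this ring. The vector $s=v-\mu q(v)\beta^{-1}v'$ satisfies
\[
q(s)=q(v)(1-\mu+\epsilon\mu^2)=0\,,\qquad b(s,v')=\beta(1-2\epsilon\mu)\in\OO(U'')^*\,.
\]
Thus $s\in S_W(\OO(U''))$, and we conclude by Lemma\;\ref{nbhd} (ii).

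\medskip

Step 2. \emph{Let $Z'\subseteq Z$ be a cell, $0\neq f\in A$ and $a\notin\Lambda$. If the cells}
\[
Z_1=Z'\cap\{x(f)\ge a\}\quad\text{\emph{and}}\quad Z_2=Z'\cap\{x(f)\le a\}
\]
\emph{are good, then $Z'$ is good.}

Choose neighborhoods $N_i\subseteq U$ of $Z_i$ and vectors $s_i\in S_W(\OO(N_i))$. The cell $Z_{12}=Z_1\cap Z_2$ has level $j+1$, and $N_1\cap N_2$ is a neighborhood of it. Lemma\;\ref{move}, applied over $B=\OO(N_1\cap N_2)$, gives a vector $s$ and a common partner $u$ of $s$ and $s_2$.

By Lemma\;\ref{abh}, the support in $B$ of any point of $\wt{Z}_{12}$ has height $<n-j-1$. So the open set of points at which $s_1$ and $s$ are independent modulo $W$ contains $\wt{Z}_{12}$. It therefore contains a neighborhood $N_{12}$ of $Z_{12}$. The independence then holds at every maximal ideal of $\OO(N_{12})$.

It follows that over $\OO(N_{12})$ the given frame, followed by $s_1,s$, is a frame of length $j+1$. Indeed, (a) and (b) are clear. The inequality in (c) holds over $B$ by Lemma\;\ref{move} (ii), and it passes to $\OO(N_{12})$ by flatness. Let $W'$ be the span of this longer frame. By the induction hypothesis, after shrinking $N_{12}$ there exists $p\in S_{W'}(\OO(N_{12}))$.

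Over $\OO(N_{12})$, the vectors $s_1,s,p$ form a basis of a direct summand of $V/W$. Hence there is $e\in W^\perp$ with
\[
b(e,s_1)=b(e,s)=b(e,p)=1\,.
\]
Since $p$ is isotropic and orthogonal to $W$, $s_1$ and $s$, the vector $e'=e-q(e)p$ is a common partner of $s_1$ and $s$. So
\[
s_2\,,\;u\,,\;s\,,\;e'\,,\;s_1
\]
is a sequence of successive partners over $\OO(N_{12})$.

By Lemma\;\ref{nbhd} (i), the sets $N_1,N_2,N_{12}$ contain thickenings of $Z_1,Z_2,Z_{12}$ respectively. So if $U'$ is a small enough thickening of $Z'$ and $a'\in\QQ$ is close enough to $a$, the sets
\[
U_1=U'\cap X^+(f,a')\,,\qquad U_2=U'\cap X^-(f,a')
\]
satisfy $U_1\subseteq N_1$, $U_2\subseteq N_2$ and $U_1\cap U_2\subseteq N_{12}$. In particular $U'\subseteq U$. Lemma\;\ref{glue} now gives $S_W(\OO(U'))\ne\emptyset$.

\medskip

Step 3. Since $Z$ is compact, there are finitely many cells $C_x$ as in Step 1 such that every point of $Z$ satisfies strictly all the inequalities of one of them. Let $(f_l,a_l)$, $1\le l\le k$, be all the pairs occurring in their inequalities. Imposing on $Z$, for each $l$, one of the two conditions $x(f_l)\ge a_l$ and $x(f_l)\le a_l$, we obtain $2^k$ cells.

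Each of these is good. This is clear for an empty one. A nonempty one has a point satisfying strictly the inequalities of some $C_x$. These inequalities must then be among the conditions imposed, so the cell lies in $Z\cap C_x$. By Step 2 we can drop the conditions for $l=k,k-1,\dotsc,1$ in turn. Hence $Z$ is good.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{hasse}}

\begin{proof}[Proof of Thm.\;$\ref{main}$]
Splitting off a hyperbolic plane lowers both sides of the inequality by $1$. So it suffices to show that a form $q=\langle a_1,\dotsc,a_r\rangle$, $a_i\in R$, with $i(q_{L_w})\ge n$ for all $w\in\Omega_R$ is isotropic.

In the ideal along which $R$ is henselian, choose $t\ne0$ such that $R[1/t]$ is regular and every $a_i$ is invertible in $R[1/t]$. The pair $(R,tR)$ is henselian. Let $\wh{R}$ be the $t$-adic completion of $R$; it is noetherian of dimension $\le n$. Since $R$ is excellent, the approximation theorem of Artin and Popescu \cite[Tag\;0AH5]{St} applies: every solution in $\wh{R}$ of a finite system of polynomial equations over $R$ is a $t$-adic limit of solutions in $R$. The equation $T_1T_2=0$ shows that $\wh{R}$ is a domain.

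Let $x$ be a point of the Berkovich spectrum of $\wh{R}[1/t]$ and $\fp$ its support in $R$. The regular local ring $R_\fp$ is dominated by a valuation ring of $L$ with the same residue field $\kappa(\fp)$. Composing with the valuation induced by $x$ on $\kappa(\fp)$, we get a valuation $v$ of $L$, nonnegative on $R$, with $v(t)>0$. Let $L^h$ be the henselization of $L$ at $v$. Prop.\;\ref{allval} gives $i(q_{L^h})\ge n$.

The corresponding coarsening of the valuation of $L^h$ has as residue field the henselization of $\kappa(\fp)$ at $x$, which embeds in $\HH(x)$. So there is a place from $L^h$ to $\HH(x)$ extending the map $R[1/t]\to\HH(x)$. The $a_i$ are units for this place, and a totally isotropic subspace specializes to one of the same dimension. Hence $i(q_{\HH(x)})\ge n$.

By Thm.\;\ref{oka}, $q$ has a nontrivial zero over $\wh{R}[1/t]$, hence over $\wh{R}$. By approximation, it has one over $R$.
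\end{proof}

\begin{remark}
The invertibility of $2$ in $R$ was needed only for Prop.\;\ref{allval}. If we merely assume $\mathrm{char}\,L\ne2$, we may choose $t$ divisible by $2$. So Thm.\;\ref{main} holds for dyadic rings such as $\mathbb{Z}_2[\![x_1,\dotsc,x_{n-1}]\!]$, provided that the fields $L_w$ are replaced by the henselizations of $L$ at all nontrivial valuations which are nonnegative on $R$.
\end{remark}

\begin{proof}[Proof of Thm.\;$\ref{hasse}$]
We use the standard properties of Pfister forms in \cite[Chapt.\;X]{Lam}.

(i) By Thm.\;\ref{main}, an anisotropic form in the kernel has rank at most $2n-2<2^m$. It is zero by the Arason--Pfister Hauptsatz.

(ii) By Thm.\;\ref{main}, it is enough to check that over any field where $q$ is isotropic, its Witt index is at least $2^{m-1}$. If $\pi$ is isotropic there, then $q$ is hyperbolic of rank $\ge2^m$. Otherwise write $\varphi=\langle a_1,\dotsc,a_k\rangle$ and take a nontrivial zero $\sum a_i\pi(v_i)=0$. Put $c_i=\pi(v_i)$ if $v_i\ne0$, and $c_i=1$ if $v_i=0$. Since $c_i\pi\cong\pi$, we have $q\cong\pi\otimes\langle a_1c_1,\dotsc,a_kc_k\rangle$. The second factor is isotropic, so $q$ contains $\pi\otimes\langle1,-1\rangle$.

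(iii) A nonzero element $g$ of a field is a sum of $2^{m-1}$ squares if and only if $2^{m-1}\times\langle1,-g\rangle$ is isotropic. So (iii) follows from (ii).
\end{proof}

\section{Proof of Theorem \ref{sharp}}

Put $D=2^{m-1}=n-1$. In $P=\RR[u_1,\dotsc,u_n]$ let
\[
\sigma=u_1+\cdots+u_n\,,\qquad g_i=u_i^2-\sigma^3\,.
\]
The $g_i$ are irreducible and pairwise non-associate. So
\[
\wt{Y}=\Spec P[z_1,\dotsc,z_n]/(z_1^2-g_1,\dotsc,z_n^2-g_n)
\]
is integral and normal. Let $Y$ be its quotient by the involution $\iota:z\mapsto-z$, let $o\in Y$ be the unique point above $u=0$, and let $R$ be the henselization of the local ring of $Y$ at $o$. This is a normal excellent henselian local domain of dimension $n$, with maximal ideal $\mathfrak{m}$ and residue field $\RR$. We take $g=g_1$ and $\pi=D\times\langle1,-g\rangle$. Thm.\;\ref{sharp} results from the two lemmas below.

\begin{lemma}
The form $\pi$ is hyperbolic over $L_w$ for every $w\in\Omega_R$.
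\end{lemma}

\begin{proof}
The $g_i$ have only finitely many common complex zeros, so they generate an $\mathfrak{m}$-primary ideal of $R$. For a prime $\fp\ne\mathfrak{m}$, choose $g_i\notin\fp$ and let $\pi_\fp$ be the form $D\times\langle1,-g_i\rangle$ over $\kappa(\fp)$. Since $g_ig_j=(z_iz_j)^2$ with $z_iz_j\in R$, it does not depend on the choice of $i$, and $\pi_{(0)}=\pi$.

We show by induction on $\dim R/\fp$ that $\pi_\fp$ is hyperbolic over the completion at every $w\in\Omega_{R/\fp}$, and that $\pi_\fp$ is itself hyperbolic if $\fp\ne0$. Let $\fq\supsetneq\fp$ be the center of $w$.

If $\fq=\mathfrak{m}$, choose $i$ with $w(u_i)$ minimal. This value is finite and positive, so $g_i=u_i^2(1-\sigma^3/u_i^2)$ is a nonzero square in the completion. If $\fq\neq\mathfrak{m}$, choose $g_i\notin\fq$. Then $\pi_\fq$ is hyperbolic by induction, and Hensel's lemma applies. In both cases $\pi_\fp$ is hyperbolic at $w$.

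Finally, if $\fp\ne0$, then $\dim R/\fp\le D$. So the Pfister form $\pi_\fp$ is isotropic by Thm.\;\ref{main} for $R/\fp$, and hence hyperbolic.
\end{proof}

The anisotropy is proved by a variant of the Hopf--Stiefel argument. For the use of real projective spaces in lower bounds for sums of squares in rings, see \cite{DLP}.

\begin{lemma}
The form $\pi$ is anisotropic over $L$.
\end{lemma}

\begin{proof}
Suppose not. Then $\pi$ is isotropic over the function field of a connected affine \'etale neighborhood $(Y',o')$ of $(Y,o)$ with $o'$ real. The map $Y'(\RR)\to Y(\RR)$ is a local homeomorphism at $o'$.

Let $U\subseteq Y'$ be the set of smooth points where some $g_i$ is invertible. The cover $\wt{Y}\to Y$ pulls back to an \'etale double cover of $U$. Its anti-invariant functions form a line bundle $\mathcal{M}$, generated by the $z_i$. Squaring is a nonsingular quadratic form on $\mathcal{M}$, with generic fiber $\langle g\rangle$.

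For small $\varepsilon>0$ consider the subset
\[
K=\Big\{(u,z)\;\Big|\;u_i=\sqrt{z_i^2+\varepsilon^3}\,,\;\;\sum_iu_i=\varepsilon\Big\}\subseteq\wt{Y}(\RR)\,.
\]
The even function $z\mapsto\sum_i\sqrt{z_i^2+\varepsilon^3}$ increases strictly to infinity along each ray, starting from $n\varepsilon^{3/2}<\varepsilon$. So $K$ is a sphere $S^D$ on which $\iota$ acts as the antipodal map, and $K$ shrinks to the origin as $\varepsilon\to0$. On $K$ we have $u_i\ge\varepsilon^{3/2}$, and therefore
\[
\det\Big(\frac{\partial g_i}{\partial u_j}\Big)=\Big(1-\frac{3\varepsilon^2}{2}\sum_i\frac1{u_i}\Big)\prod_i2u_i\;\ne\;0\,.
\]
Thus $\wt{Y}$ is smooth along $K$, and we obtain an embedding of $K/\iota=\RR\mathbb{P}^D$ in $U(\RR)$. Along it, $\mathcal{M}$ is the M\"obius line bundle and its form is positive definite.

Let $C$ be the connected component of $U(\RR)$ containing $K/\iota$. The form on $\mathcal{M}$ is positive definite over all of $C$, and the class $\lambda=w_1(\mathcal{M})\in H^1(C,\mathbb{Z}/2)$ satisfies $\lambda^D\ne0$.

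The form $\pi$ extends to the bundle $\OO_U^D\oplus\mathcal{M}^D$ as the difference of the two sums of squares. By Hironaka's theorem, there is a proper birational morphism $\phi:U'\to U$, with $U'$ smooth, such that a generic isotropic line extends to an isotropic line subbundle
\[
\mathcal{N}\subseteq\OO_{U'}^D\oplus\phi^*\mathcal{M}^D\,.
\]
Here the exponent $D$ denotes a direct sum of $D$ copies. Let $C'\subseteq U'(\RR)$ be the preimage of $C$. Over $C'$ the form is definite on each of the two summands, so $\mathcal{N}$ projects injectively to each of them in every fiber. Hence the direct sums of $D$ copies of $\mathcal{N}^\vee$ and of $\mathcal{N}^\vee\otimes\phi^*\mathcal{M}$ both have nowhere vanishing sections over $C'$. Their top Stiefel--Whitney classes vanish. With $e=w_1(\mathcal{N})$, this reads
\[
e^D=0\quad\text{and}\quad(e+\phi^*\lambda)^D=0\,.
\]
Since $D$ is a power of $2$, we get $\phi^*(\lambda^D)=0$.

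But $C'\to C$ is a proper map of $n$-dimensional manifolds which is a diffeomorphism over a dense open subset. It has degree $1$ modulo $2$, so by Poincar\'e duality $\phi^*$ is injective on cohomology with coefficients in $\mathbb{Z}/2$. This contradicts $\lambda^D\ne0$.
\end{proof}

\end{document}
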